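\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=false]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\numberwithin{equation}{section}

\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cT{{\mathcal T}}
\def\cW{{\mathcal W}}
\def\cY{{\mathcal Y}}
\def\fg{{\mathfrak g}}
\def\fn{{\mathfrak n}}
\def\sD{{\mathsf D}}
\def\bKL{{\mathbf{KL}}}
\def\ux{{\underline x}}
\def\uy{{\underline y}}
\def\uz{{\underline z}}
\def\umu{{\underline\mu}}
\def\uN{{\underline N}}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Loc}{Loc}
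\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coeff}{coeff}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\pagestyle{plain}

\title{Kernel vertex algebras and quantum geometric Langlands duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Frenkel and Gaiotto conjectured that the kernel vertex algebras of $S$-duality are the kernels of equivalences between categories of twisted $D$-modules on $\Bun_G$. We prove this at every irrational level and in every genus, for all simply-laced groups with integral character lattice. These include $\mathrm{GL}_N$, $\mathrm{SO}_{2N}$ and the adjoint groups of type $ADE$. For groups with unimodular character lattice, we obtain an explicit kernel for the quantum geometric Langlands equivalence, a new proof that this equivalence exists, and a vertex algebra kernel for every element of $\mathrm{PSL}_2(\mathbb Z)$. The main input from representation theory is the coset realization of principal $\cW$-algebras.
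\end{abstract}

\maketitle

\section{Introduction}\label{section:intro}

Let $G$ be a connected reductive group over $\mathbb C$, and let $X$ be a smooth connected projective curve. A vertex algebra with an affine symmetry of type $G$ can be twisted by any $G$-bundle on $X$, and the chiral homologies of these twists form a twisted $D$-module on the moduli stack $\Bun_G$. A vertex algebra with two commuting affine symmetries therefore gives a twisted $D$-module on $\Bun_G\times\Bun_G$, and so a functor between categories of twisted $D$-modules.

Creutzig and Gaiotto \cite{CG} found a family of vertex algebras of this kind in their study of $S$-duality. They are called quantum geometric Langlands kernel vertex algebras, and Creutzig and Linshaw \cite[Section 10]{CL} proposed them as the mechanism behind the trialities of $\cW$-algebras. The name expresses the expectation, formulated as a conjecture by Frenkel and Gaiotto \cite{FG}, that the resulting functors are the equivalences of the quantum geometric Langlands program. The purpose of this paper is to prove this.

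\subsection{Main Theorem}

Let $\Lambda$ be the character lattice of a maximal torus of $G$. Throughout the paper we assume the following.
\begin{itemize}
\item[($*$)] $\Lambda$ is equipped with a positive definite, $\mathbb Z$-valued, Weyl group invariant form $(\ ,\ )$ for which all roots have norm $2$.
\end{itemize}
Every adjoint group of type $ADE$ satisfies ($*$). The form is unimodular for $\mathrm{GL}_N$, for $\mathrm{SO}_{2N}$, and for $E_8$ and its Levi subgroups. Thus every type $ADE$ also occurs with $\Lambda$ unimodular, and in that case $G$ is its own Langlands dual. We fix a square root of the canonical bundle $\omega$ of $X$.

All levels are critically shifted and \emph{irrational}, that is, they lie in $\mathbb C\setminus\mathbb Q$. Let $V^\kappa$ be the affine vertex algebra of $\fg=\mathrm{Lie}(G)$ at level $\kappa$. Let $V^\kappa_\lambda$ be the Weyl module with dominant highest weight $\lambda\in\Lambda_+$, and set $\lambda^*=-w_0\lambda$. For $n\in\mathbb Z$, the \emph{kernel vertex algebra} is
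\begin{equation}\label{eq:A}
A^n_\kappa=\bigoplus_{\lambda\in\Lambda_+}V^{\ell}_\lambda\otimes V^{-\kappa}_{\lambda^*},\qquad \frac1\ell=\frac1\kappa+n,
\end{equation}
where the summand labelled by $\lambda$ has parity $n(\lambda,\lambda)$. It has a unique structure of simple vertex superalgebra extending $V^\ell\otimes V^{-\kappa}$; see Theorem \ref{thm:kernel}.

Let $\sD_\kappa$ be the DG category of $D$-modules on $\Bun_G$ twisted at level $\kappa$. For a vertex algebra $B$ with an integrable action of $V^\kappa$, let $\Loc(B)\in\sD_\kappa$ be its sheaf of derived coinvariants. The fibre of $\Loc(B)$ at a bundle $P$ is the chiral homology $C(X,B^P)$ of the twist of $B$ by $P$. If $U$ has an integrable action of $V^\ell\otimes V^{-\kappa}$, we write
\[
\Psi_U:\sD_\kappa\longrightarrow\sD_\ell
\]
for the integral transform whose kernel is the sheaf $\Loc(U)$ on $\Bun_G\times\Bun_G$. Finally, $U*B$ denotes the convolution of $U$ and $B$ by relative semi-infinite cohomology.

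\begin{thm}\label{thm:main}
Let $G$ satisfy \textup{($*$)}, let $\kappa$ be irrational, let $n\in\mathbb Z$, and set $\frac1\ell=\frac1\kappa+n$. Then
\[
\Psi_{A^n_\kappa}:\sD_\kappa\longrightarrow\sD_\ell
\]
is an equivalence, with inverse $\Psi_{A^{-n}_\ell}$. Moreover,
\[
\Psi_{A^m_\ell}\circ\Psi_{A^n_\kappa}\cong\Psi_{A^{m+n}_\kappa},\qquad
\Psi_{A^n_\kappa}\big(\Loc(B)\big)\cong\Loc(A^n_\kappa*B)
\]
for all $m\in\mathbb Z$ and every vertex algebra $B$ with an integrable action of $V^\kappa$.
\end{thm}

This is the conjecture of \cite[Section 1]{FG} for the algebras \eqref{eq:A}, with coinvariants understood in the derived sense. We note some special cases.
\begin{enumerate}
\item For $G=\mathrm{GL}_N$ and $n=1$, the algebra \eqref{eq:A} is the algebra $A[\mathfrak{sl}_N,\ell]$ of \cite{CL} tensored with a rank one Heisenberg algebra, up to the Chevalley involution on one affine factor.
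\item For $G$ adjoint of type $ADE$ and $n=1$, it is the root lattice part of the kernel of \cite{CG}.
\item For $G$ a torus, we obtain a twisted Fourier transform of the kind constructed by Polishchuk and Rothstein \cite{PR}.
\item For $n=0$, it is the algebra $\cD_\kappa$ of chiral differential operators on $G$, and the functor is the identity. This case is known \cite{Ro,GLC2} and is used in the proof.
\end{enumerate}

Let $L=V_\Lambda$ be the lattice vertex superalgebra, which carries an affine action of level one. If $\Lambda$ is unimodular, then $\Theta=\Loc(L)$ is a line bundle, and tensoring with it is an equivalence $\sD_\kappa\cong\sD_{\kappa+1}$. For dominant coweights $\umu=(\mu_i)$ placed at distinct points of $X$, let $\coeff_\umu$ be the corresponding Whittaker coefficient, and let $V_{\umu^*}$ be the collection of Weyl modules $V_{\mu_i^*}$ placed at these points.

\begin{thm}\label{thm:langlands}
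Suppose in addition that $\Lambda$ is unimodular, and let $\psi$ be irrational.
\begin{enumerate}
\item The functor
\[
S=\Theta^{-1}\circ\Psi_{A^1_{\psi-1}}\circ\Theta^{-1}:\ \sD_\psi\longrightarrow\sD_{-1/\psi}
\]
is an equivalence. Up to a cohomological shift, it satisfies
\[
\coeff_\umu(S\cF)\cong\big\langle\Loc(V^{-\psi}_{\umu^*}),\cF\big\rangle,\qquad \cF\in\sD_\psi,
\]
where $\langle\ ,\ \rangle$ is the pairing of $\sD_{-\psi}$ with $\sD_\psi$.
\item If $U$ is any convolution product of algebras of the form $A^n_\kappa$ and $\cD_\kappa\otimes L$, then $\Psi_U$ is an equivalence. For every $\gamma\in\mathrm{PSL}_2(\mathbb Z)$ there is such an equivalence $\sD_\psi\cong\sD_{\gamma(\psi)}$.
\end{enumerate}
\end{thm}

The formula in (1) says that $S$ matches Whittaker sheaves with localizations of Weyl modules, which is the characteristic property expected of the quantum Langlands functor \cite{FG}. The algebras in (2) are chains of principal $\cW$-algebras with an affine vertex algebra at each end, as in the junction calculus of \cite{FG}.

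\subsection{Outline of proof}

The category $\sD_\kappa$ is a quotient of the Kazhdan--Lusztig category $\bKL_\kappa$ over the Ran space of $X$. Convolution with $A=A^1_\kappa$ is an equivalence $\Phi:\bKL_\kappa\to\bKL_\ell$, and we must show that it identifies the kernels of the two localization functors. There are three steps.
\begin{enumerate}
\item We show that $\cD_\kappa\otimes L$ contains the Drinfeld--Sokolov reduction of $A$, and that as a module over this subalgebra it is a direct sum of twisted Drinfeld--Sokolov reductions of $A$. This comes from the coset theorem of \cite{ACL} and a uniqueness theorem for $A$.
\item We deduce that every fibre of $\Loc(M)$, after tensoring with a nonzero vector space, is built out of Whittaker coefficients of $\Loc(\Phi M)$. Hence $\Loc(\Phi M)=0$ implies $\Loc(M)=0$.
\item Exchanging the two affine factors of $A^1_\kappa$ gives $A^1_{-\ell}$. We apply step (2) at level $-\ell$ and dualize, which gives the opposite implication.
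\end{enumerate}

\subsection{Earlier work}

The algebras \eqref{eq:A} were constructed for $\mathfrak{sl}_2$ in \cite{CG}. Moriwaki \cite{Mo} constructed them in higher rank by twisting braided tensor categories, and the twisted equivalences needed for this are known in all types $ADE$ by \cite{CDN}. Creutzig and Nakatsuka \cite{CN} related shifted equivariant $\cW$-algebras to the coset theorem, and convolution with the kernels was studied in \cite{CL,CLNS}. Section \ref{section:kernels} builds on these ideas, and we claim no novelty for the existence statement there.

The idea that conformal blocks of $\cW$-algebras underlie quantum Langlands duality goes back to Stoyanovsky \cite{St} and is developed in \cite{FG}. The properties of Kac--Moody localization that we need are due to Beilinson and Drinfeld \cite{BD}, Rozenblyum \cite{Ro}, Chen and Fu \cite{CF}, and Arinkin et al.\ \cite{GLC2}.

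The existence of a quantum geometric Langlands equivalence at irrational level, for every simple group, was recently proved in \cite{OAI}. We do not use that result, and we do not compare its functor with ours. As far as we know, it had not been shown for any nonabelian $G$ and $n\neq0$ that the algebras \eqref{eq:A} give invertible kernels.

\subsection{Outlook}

Some parts of the picture in \cite{FG} are not covered here.

\smallskip

\noindent{\bf Other groups and levels}. We do not treat non-simply-laced groups, or groups such as $\mathrm{SL}_N$ whose character lattice is not integral. Condition ($*$) is used to form $L$ and to apply the coset theorem. Irrationality of the level is used throughout.

\smallskip

\noindent{\bf Relations}. Theorem \ref{thm:langlands} provides a kernel for each element of $\mathrm{PSL}_2(\mathbb Z)$. We do not prove that different convolution products representing the same element give the same functor up to the Chevalley involution, beyond the relations in Theorem \ref{thm:main}.

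\section{Vertex algebras}\label{section:VOAs}

By a vertex algebra we mean a conformal vertex superalgebra, graded by $\frac12\mathbb Z$, on which the positive Virasoro modes act locally nilpotently. The weights need not be bounded below, and parity need not be correlated with weight. All categories are tacitly tensored with super vector spaces, and modules are identified up to parity. Forgetting parity turns an equivalence which is linear over super vector spaces into an equivalence of the original categories, so this convention does not weaken our theorems. If $\Lambda$ is even, it is only needed for ghosts.

\subsection{Affine vertex algebras and convolution}

The form in ($*$) identifies the cocharacter lattice with the dual lattice $\Lambda^\vee\supseteq\Lambda$, and it defines an invariant form on $\fg$. The algebra $V^\kappa$ is attached to the form $\kappa(\ ,\ )-\frac12\mathrm{Kil}$, where $\mathrm{Kil}$ is the Killing form. The Weyl module $V^\kappa_\mu$ makes sense for all $\mu\in\Lambda^\vee_+$.

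A $V^\kappa$-module is \emph{integrable} if the action of $\fg[[t]]$ integrates to $G[[t]]$. Integrable modules form the category $\KL_\kappa$. It is semisimple with simple objects $V^\kappa_\lambda$, $\lambda\in\Lambda_+$, and its finite length objects form a rigid braided tensor category \cite{KL}. An integrable action on a vertex algebra $B$ is a homomorphism $V^\kappa\to B$ for which $B$ is integrable and the currents are primary of weight one.

\begin{defn}
A vertex algebra is \emph{of type $(\ell,\kappa)$} if it is equipped with an integrable action of $V^\ell\otimes V^{-\kappa}$.
\end{defn}

For $M\in\KL_{-\kappa}$ and $N\in\KL_\kappa$, let $M*N$ be the semi-infinite cohomology of $M\otimes N$ relative to $\fg$. By \cite{FGZ} it is concentrated in degree zero, and
\begin{equation}\label{eq:FGZ}
V^{-\kappa}_{\lambda^*}*V^\kappa_\mu=\begin{cases}\mathbb C&\lambda=\mu,\\0&\lambda\neq\mu.\end{cases}
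\end{equation}
If $U'$ is of type $(\ell',\ell)$ and $U$ is of type $(\ell,\kappa)$, then $U'*U$ is a vertex algebra of type $(\ell',\kappa)$.

The algebra $\cD_\kappa$ of chiral differential operators is the universal vertex algebra generated by $V^\kappa$ and the commutative algebra $\cO(G)$, subject to $\xi(z)f(w)\sim(\xi f)(w)(z-w)^{-1}$. Here $\xi\in\fg$ acts as an invariant vector field. This algebra is simple, it is of type $(\kappa,\kappa)$, it is a two-sided unit for convolution, and
\begin{equation}\label{eq:CDO}
\cD_\kappa=\bigoplus_{\lambda\in\Lambda_+}V^\kappa_\lambda\otimes V^{-\kappa}_{\lambda^*}.
\end{equation}
See \cite{AG,Zh,Ar}.

\subsection{Principal $\cW$-algebras}

For $\mu\in\Lambda^\vee_+$, let $H_\mu$ be the Drinfeld--Sokolov reduction for the character $e_i\otimes f\mapsto\mathrm{Res}\,t^{(\mu,\alpha_i)}f\,dt$ of $\fn((t))$. If $U$ has an integrable action of $V^\ell$, then $H_0(U)$ is a vertex algebra, and spectral flow by $\mu$ makes $H_\mu(U)$ into an $H_0(U)$-module. Set
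\[
\cW^\ell=H_0(V^\ell),\qquad T^\ell_{\lambda,\mu}=H_\mu(V^\ell_\lambda).
\]
The simple modules of $L=V_\Lambda$ are $L_\nu=V_{\Lambda+\nu}$, for $\nu\in\Lambda^\vee/\Lambda$.

\begin{thm}\label{thm:W}
Let $\ell$ be irrational and let $\lambda,\mu\in\Lambda^\vee_+$.
\begin{enumerate}
\item \cite{AF} The cohomology $H_\mu(V^\ell_\lambda)$ lies in degree zero. The modules $T^\ell_{\lambda,\mu}$ are simple and pairwise nonisomorphic. Under Feigin--Frenkel duality $\cW^\ell\cong\cW^{1/\ell}$, we have $T^\ell_{\lambda,\mu}\cong T^{1/\ell}_{\mu,\lambda}$.
\item \cite{ACL} If $\ell=1+\frac1a$, there is a conformal embedding $V^{a+1}\otimes\cW^\ell\subseteq V^a\otimes L$, and
\[
V^a_\mu\otimes L_\nu\cong\bigoplus_{\lambda\in(\Lambda+\mu+\nu)_+}V^{a+1}_\lambda\otimes T^\ell_{\lambda,\mu}.
\]
\item \cite{CDN}, see also \cite{AFO26}. The $T^\ell_{\lambda,\mu}$ lie in a vertex tensor category of $\cW^\ell$-modules, and $T^\ell_{\lambda,0}\boxtimes T^\ell_{0,\mu}\cong T^\ell_{\lambda,\mu}$. The modules $T^\ell_{\lambda,0}$ with $\lambda\in\Lambda_+$ span a semisimple rigid braided subcategory $\cC_\ell$.
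\item \cite{Ar} The vertex algebra $H_0(\cD_\ell)=\bigoplus_{\lambda\in\Lambda_+}T^\ell_{\lambda,0}\otimes V^{-\ell}_{\lambda^*}$ is simple.
\end{enumerate}
\end{thm}

The references treat simple Lie algebras. The reductive case follows by taking tensor products, and in (4) by taking invariants under a finite central subgroup. For the centre of $\fg$, $T^\ell_{\lambda,\mu}$ is the Fock module of level $\ell$ and charge $\lambda-\ell\mu$. To check (2) there, let $J_1$ and $J_2$ be Heisenberg fields of levels $a$ and $1$, acting with charges $\mu$ and $\lambda-\mu$. Then $J_2-J_1/a$ commutes with $J_1+J_2$, has level $\ell$, and acts with charge $\lambda-\ell\mu$.

\subsection{Transport of extensions}

Let $\cC$ be $\KL_\ell$ or $\cC_\ell$. Conformal extensions lying in the direct limit completion of $\cC\boxtimes\KL_a$ are the same as commutative algebras in this category, and their modules in this category are the local modules \cite{HKL,CKM,CMY}. Given such an extension $U$ and a braided equivalence $\phi:\KL_a\to\KL_b$, we obtain an extension $\phi U$ by applying $\phi$ to the second factor. It is simple if and only if $U$ is.

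\begin{lemma}\label{lem:transport}
Let $U$ be an extension in $\KL_\ell\boxtimes\KL_a$, and let $U'$ be an extension in $\KL_{\ell'}\boxtimes\KL_{-\ell}$. Then
\[
H_0(\phi U)\cong\phi H_0(U),\qquad U'*\phi U\cong\phi(U'*U).
\]
\end{lemma}

\begin{proof}
The vertex operator of $U$ is a sum of terms $\cY_1\otimes\cY_2$, where $\cY_1$ and $\cY_2$ are intertwining operators for $V^\ell$ and $V^a$, respectively. Passing to $\phi U$ replaces $\cY_2$ by its image under $\phi$ and leaves $\cY_1$ unchanged. The two BRST differentials do not involve the second factor. So either reduction replaces $\cY_1$ by an induced operator on cohomology and leaves $\cY_2$ unchanged.
\end{proof}

\begin{lemma}\label{lem:mirror}
Let $b$ be irrational, and let $U=\bigoplus_{\lambda\in\Lambda_+}T^\ell_{\lambda,0}\otimes V^b_{\lambda^*}$ be a simple extension of $\cW^\ell\otimes V^b$. Then $U\cong\phi H_0(\cD_\ell)$ for a braided equivalence $\phi:\KL_{-\ell}\to\KL_b$, which sends $V^{-\ell}_{\lambda^*}$ to $V^b_{\lambda^*}$ with the parity of the corresponding summand of $U$.
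\end{lemma}

\begin{proof}
This is the mirror equivalence of \cite{CKM,McR}. The multiplication of $U$ makes $\tau_U(T)=\Hom_{\cC_\ell}(\cW^\ell,T\boxtimes U)$ into a lax monoidal, braid-reversing functor $\cC_\ell\to\KL_b$. The algebra $U$ is the image of the canonical algebra of $\cC_\ell\boxtimes\cC_\ell^{\mathrm{rev}}$ under $\mathrm{id}\boxtimes\tau_U$. Since $U$ is simple and $\cW^\ell$, $V^b$ are mutual commutants in it, $\tau_U$ is a monoidal equivalence. The same holds for $H_0(\cD_\ell)$ by Theorem \ref{thm:W} (4). Take $\phi=\tau_U\circ\tau_{H_0(\cD_\ell)}^{-1}$.
\end{proof}

\section{The structure of the kernel vertex algebras}\label{section:kernels}

\subsection{Uniqueness}

\begin{lemma}\label{lem:uniqueCDO}
Every purely even simple extension $U$ of $V^\ell\otimes V^{-\ell}$ with decomposition $\bigoplus_{\lambda\in\Lambda_+}V^\ell_\lambda\otimes V^{-\ell}_{\lambda^*}$ is isomorphic to $\cD_\ell$ as an extension.
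\end{lemma}

\begin{proof}
The conformal weights of $U$ are nonnegative, so its weight zero subspace $R$ is a commutative algebra with an action of $G\times G$. We have $R=\bigoplus_\lambda R_\lambda$ with $R_\lambda=E_\lambda\otimes E_{\lambda^*}$, where $E_\lambda$ is the irreducible $G$-module of highest weight $\lambda$.

Since $U$ is simple, the product of the summands labelled $\lambda$ and $\lambda^*$ has a nonzero component in $V^\ell\otimes V^{-\ell}$. An intertwining operator among simple Weyl modules is determined by its component on top levels. Therefore multiplication followed by projection to $R_0=\mathbb C$ is a nonzero invariant pairing $R_\lambda\otimes R_{\lambda^*}\to\mathbb C$, and this pairing is nondegenerate.

As $R$ has countable dimension, there is an algebra homomorphism $x:R\to\mathbb C$. Using the first copy of $G$, define
\[
R\to\cO(G),\qquad r\mapsto\big(g\mapsto x(g\cdot r)\big).
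\]
The kernel is an ideal stable under $G\times1$. If it were nonzero, it would meet some $R_\lambda$. By nondegeneracy it would then meet $R^{G\times1}=\mathbb C$, which is impossible. So the map is injective, and it is bijective because both sides contain each $E_\lambda$ with multiplicity $\dim E_\lambda$.

The second copy of $G$ commutes with the first, so it acts on $\cO(G)$ by translations on the other side, through a homomorphism $\sigma:G\to G$. By the decomposition of $R$, $\sigma$ fixes the isomorphism class of every irreducible module. Hence $\sigma$ is an inner automorphism, and after translating $x$ we may assume that it is the identity.

For weight reasons, the subalgebras $V^\ell$ and $R\cong\cO(G)$ of $U$ satisfy the defining relations of $\cD_\ell$. The resulting homomorphism $\cD_\ell\to U$ is injective because $\cD_\ell$ is simple. It is surjective because the $V^\ell$-isotypic components of the two sides have the same finite graded dimensions. It preserves the commutant $V^{-\ell}$ of $V^\ell$. It is the identity there, since a current of $V^{-\ell}$ is determined by the action of its zero mode on $R$.
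\end{proof}

\begin{thm}\label{thm:kernel}
For every $n\in\mathbb Z$, the module \eqref{eq:A} has a structure of simple extension of $V^\ell\otimes V^{-\kappa}$, unique up to isomorphism. Moreover:
\begin{enumerate}
\item $A^0_\kappa=\cD_\kappa$ and $A^m_\ell*A^n_\kappa\cong A^{m+n}_\kappa$.
\item Exchanging the two affine factors of $A^n_\kappa$ gives $A^n_{-\ell}$.
\end{enumerate}
\end{thm}

\begin{proof}
First let $n=1$, so that $\ell=\frac{\kappa}{\kappa+1}$. Apply Theorem \ref{thm:W} (2) with $a=-\kappa-1$, and compose with the automorphism of $\cW^\ell$ induced by $-w_0$. For $\mu\in\Lambda_+^\vee$ this gives
\begin{equation}\label{eq:coset1}
V^{-\kappa-1}_{\mu^*}\otimes L_\mu\cong\bigoplus_{\lambda\in\Lambda_+}T^\ell_{\lambda,\mu}\otimes V^{-\kappa}_{\lambda^*}.
\end{equation}
For $\mu=0$ the left side is a simple vertex algebra, and the summand labelled $\lambda$ has parity $(\lambda,\lambda)$. Lemma \ref{lem:mirror} gives a braided equivalence $\KL_{-\ell}\to\KL_{-\kappa}$.

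By composing such equivalences and their inverses, we obtain for any $n$ a braided equivalence $\phi:\KL_{-\ell}\to\KL_{-\kappa}$ which preserves highest weights and shifts parity by $n(\lambda,\lambda)$. Then $\phi\cD_\ell$ is a simple extension with decomposition \eqref{eq:A}. If $U$ is another, then $\phi^{-1}U\cong\cD_\ell$ by Lemma \ref{lem:uniqueCDO}. This proves existence and uniqueness.

By Lemma \ref{lem:transport}, $A^m_\ell*\phi\cD_\ell\cong\phi A^m_\ell$ is simple, so (1) follows from uniqueness. So does (2), because $\frac1{-\kappa}=\frac1{-\ell}+n$.
\end{proof}

\subsection{Drinfeld--Sokolov reductions}

In this subsection $A=A^1_\kappa$ and $\ell=\frac\kappa{\kappa+1}$. Reducing with respect to $V^\ell$, we set
\begin{equation}\label{eq:Nmu}
\cN=H_0(A),\qquad \cN_\mu=H_\mu(A)=\bigoplus_{\lambda\in\Lambda_+}T^\ell_{\lambda,\mu}\otimes V^{-\kappa}_{\lambda^*},\qquad\mu\in\Lambda^\vee_+.
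\end{equation}

\begin{prop}\label{prop:local}${}$
\begin{enumerate}
\item $\cN\cong V^{-\kappa-1}\otimes L$, and $\cN_\mu\cong V^{-\kappa-1}_{\mu^*}\otimes L_\mu$ as $\cN$-modules. Here $V^{-\kappa}$ acts diagonally on the right.
\item Let $V^{\kappa+1}\subseteq V^\kappa\otimes L\subseteq\cD_\kappa\otimes L$ be the diagonal subalgebra. Its commutant in $\cD_\kappa\otimes L$ is isomorphic to $\cN$, compatibly with the conformal vectors and the actions of $V^{-\kappa}$. For every $\nu\in\Lambda^\vee$,
\[
\cD_\kappa\otimes L_\nu\cong\bigoplus_{\mu\in(\Lambda+\nu)_+}V^{\kappa+1}_\mu\otimes\cN_\mu
\]
as modules over $V^{\kappa+1}\otimes\cN$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $U$ be any simple extension of $\cW^\ell\otimes V^{-\kappa}$ with the same decomposition and parities as $\cN$. By Lemmas \ref{lem:mirror} and \ref{lem:transport}, $U\cong H_0(\phi\cD_\ell)$ for some $\phi$. By Theorem \ref{thm:kernel}, $\phi\cD_\ell\cong A$. Hence $U\cong\cN$. In view of \eqref{eq:coset1}, this applies to $U=V^{-\kappa-1}\otimes L$.

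Next let $I_\mu=\cN\boxtimes(T^\ell_{0,\mu}\otimes V^{-\kappa})$ be the induced module. By Theorem \ref{thm:W} (3) it has the multiplicity free decomposition \eqref{eq:Nmu}. By Frobenius reciprocity it has a nonzero map to every $\cN$-module with this decomposition. The map to the simple module \eqref{eq:coset1} is surjective, hence bijective, so $I_\mu$ is simple. It follows that every $\cN$-module with decomposition \eqref{eq:Nmu} is isomorphic to $I_\mu$. This proves (1).

For (2), apply Theorem \ref{thm:W} (2) with $a=\kappa$, noting that $1+\frac1\kappa=\frac1\ell$. Together with Theorem \ref{thm:W} (1) and \eqref{eq:CDO}, this gives
\[
\cD_\kappa\otimes L_\nu\cong\bigoplus_{\mu\in(\Lambda+\nu)_+}V^{\kappa+1}_\mu\otimes\Big(\bigoplus_{\lambda\in\Lambda_+}T^\ell_{\lambda,\mu}\otimes V^{-\kappa}_{\lambda^*}\Big).
\]
The commutant $U$ is the multiplicity space for $\nu=\mu=0$. An ideal $J\subseteq U$ generates an ideal of the simple algebra $\cD_\kappa\otimes L$ whose component with $\mu=0$ is $V^{\kappa+1}\otimes J$. Thus $U$ is simple, and the two preceding paragraphs identify it and the other multiplicity spaces.
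\end{proof}

\section{Localization}\label{section:loc}

From now on, DG categories are cocomplete and functors preserve colimits. Fibres are $!$-fibres, and geometric points may be defined over any algebraically closed extension of $\mathbb C$. All our constructions commute with such extensions of scalars. A $D$-module vanishes if all its geometric fibres do. We write $\simeq$ for an isomorphism up to a cohomological shift and tensoring with a line.

\subsection{Twisted $D$-modules}

\begin{lemma}\label{lem:support}
There is a quasi-compact open substack of $\Bun_G$ such that, for every irrational $\kappa$, restriction to it is an equivalence on $\kappa$-twisted $D$-modules.
\end{lemma}

\begin{proof}
Let $g$ be the genus of $X$, and let $P$ be a geometric point of $\Bun_G$ with Harder--Narasimhan type $\delta\in\Lambda\otimes\mathbb Q$. Outside finitely many types, either $\delta$ has nonzero central component, or $(\delta,\alpha_i)>\max(0,2g-2)$ for some simple root $\alpha_i$. In the second case $P$ reduces to the Levi subgroup of the maximal parabolic subgroup attached to $\alpha_i$.

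In both cases we obtain a homomorphism $\beta:\mathbb G_m\to\mathrm{Aut}(P)$ from a cocharacter $\beta$ with $(\beta,\delta)\neq0$. We take $\beta$ central in the first case, and a multiple of the $i$-th fundamental coweight in the second. The twisting on $B\mathbb G_m$ has parameter $\pm\kappa(\beta,\delta)$ plus a rational number. This is not an integer, so there are no nonzero twisted $D$-modules on $B\mathbb G_m$, and every object of $\sD_\kappa$ has zero fibre at $P$. Any quasi-compact open substack containing the finitely many remaining strata has the required property.
\end{proof}

Consequently $\sD_\kappa$ and $\sD_{-\kappa}$ are dual under the renormalized de Rham pairing \cite{DG}, and functors $\sD_\kappa\to\sD_\ell$ correspond to twisted $D$-modules on $\Bun_G\times\Bun_G$.

\subsection{The Ran space}

Let $\Ran$ be the space of nonempty finite subsets of $X$, and let $\int$ denote compactly supported cohomology on it. The subspace $\Ran_\uy$ of sets containing $\uy$ is homologically contractible. A sheaf $\cG$ on $\Ran$ is \emph{unital} if it comes with coherent maps $\cG_\ux\to\cG_\uz$ for $\ux\subseteq\uz$. For unital sheaves we have propagation of vacua and the K\"unneth formula,
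\begin{equation}\label{eq:ran}
\int_{\Ran_\uy}\cG\cong\int\cG,\qquad \int\cG\otimes^!\cG'\cong\int\cG\otimes\int\cG'.
\end{equation}
The first isomorphism also holds when $\uy$ varies in families. See \cite[Sections 4.3, 4.4]{BD}, \cite{Ga}, and \cite[Section 11 and appendices]{GLC2}.

We now recall some constructions from \cite[Sections 2 and 11]{GLC2}. The categories $\KL_\kappa$ form a unital factorization category with unit $V^\kappa$. Let $\bKL_\kappa$ be its category of sections over $\Ran$. Relative semi-infinite cohomology defines a pairing $\ev:\bKL_{-\kappa}\otimes\bKL_\kappa\to\sD(\Ran)$. It is a duality of factorization categories whose unit is $\cD_\kappa$. The pairing
\[
\langle Z,M\rangle=\int\ev(Z,M)
\]
identifies $\bKL_{-\kappa}$ with the dual of $\bKL_\kappa$.

For $M\in\bKL_\kappa$ and $\ux\subseteq\uz$, we may insert the vacuum at the points of $\uz\setminus\ux$ into $M_\ux$. Integrating over $\ux$ gives an object $M^+\in\bKL_\kappa$, with a natural map $\eta_M:M\to M^+$.

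A vertex algebra defines a chiral algebra on $X$, which we denote by the same letter. Let $U$ be a chiral algebra with an integrable action of $V^\kappa$, and let $\uN=(N_i)$ be integrable $U$-modules at distinct points $\uy=(y_i)$. Their Chevalley--Cousin complex is an object
\[
[U;\uN]\in\bKL_\kappa.
\]
It is supported on $\Ran_\uy$, and its fibre at $\uz$ is $\bigotimes_iN_i\otimes\bigotimes_{z\in\uz\setminus\uy}U_z$. The integral of its underlying sheaf is the chiral homology $C(X,U;\uN)$. We write $[U]$ if there are no modules. If $U$ has level $-\kappa$ and $M\in\bKL_\kappa$, then the sheaf $\ev([U;\uN],M^+)$ is unital.

\subsection{The localization functor}

Given $\mu_i\in\Lambda^\vee_+$ at distinct points $y_i$, let $\cP$ be the torus bundle $\rho^\vee(\omega)(-\sum_i\mu_iy_i)$, and let $N_\cP$ be the twist by $\cP$ of the maximal unipotent subgroup. The inclusions $\alpha_j(\cP)\subseteq\omega$ define a function $\chi$ on $\Bun_{N_\cP}$. The Whittaker coefficient $\coeff_\umu(\cF)$ is the de Rham cohomology over $\Bun_{N_\cP}$ of the pullback of $\cF$, tensored with $e^\chi$.

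The same data define a $\sD(\Ran)$-linear BRST functor $H_\umu:\bKL_\kappa\to\sD(\Ran_\uy)$. It is $H_{\mu_i}$ at the point $y_i$, and $H_0$ at all other points.

\begin{thm}[\cite{GLC2}, see also \cite{CF,Ro}]\label{thm:loc}
There is a functor $\Loc=\Loc_\kappa:\bKL_\kappa\to\sD_\kappa$ with the following properties.
\begin{enumerate}
\item $\Loc_\kappa$ has a continuous, fully faithful right adjoint $\Gamma_\kappa$, and $\Gamma_\kappa$ is the dual functor of $\Loc_{-\kappa}$.
\item $\Loc(\eta_M)$ is an isomorphism. For a geometric point $P$ of $\Bun_G$,
\[
\Loc(M)_P\simeq\big\langle[\cD_\kappa^P],M^+\big\rangle,
\]
where $\cD_\kappa$ is twisted by $P$ through its subalgebra $V^\kappa$. In particular, the fibre of $\Loc(U):=\Loc[U]$ is $C(X,U^P)$.
\item $\Loc_{\kappa+1}(M^+\otimes[L])\cong\Loc_\kappa(M)\otimes\Theta$, where $\Theta$ is the localization of $L$ for its action of level one.
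\item $\coeff_\umu(\Loc M)\simeq\int H_\umu(M^+)$.
\end{enumerate}
\end{thm}

We indicate where these statements are found; they hold at arbitrary level. The adjunction, the duality and (2) are in \cite[Sections 10--12]{GLC2}. Full faithfulness is proved in \cite[Section 13]{GLC2} on every quasi-compact open substack, and this suffices by Lemma \ref{lem:support}.

Parts (3) and (4) come from two results of \cite[Section 12]{GLC2}. The first says that the pullback of $\Loc(M)$ to the moduli stack of bundles for a subgroup is the localization of the restriction of $M^+$. Applied to the diagonal $G\subseteq G\times G$, it gives (3). The second says that for a unipotent group scheme, the de Rham cohomology of a localization is the chiral homology of the BRST reduction. Applying both results to $N_\cP$ gives (4). The character is accounted for by tensoring with the corresponding one-dimensional module, whose localization is $e^\chi$.

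By (1), the cone of $M\to\Gamma\Loc M$ lies in $\ker\Loc$. Therefore
\begin{equation}\label{eq:factor}
F\cong F\circ\Gamma\circ\Loc\quad\text{for every functor $F$ that vanishes on }\ker\Loc.
\end{equation}

\subsection{Functors defined by vertex algebras}

Let $U$ be of type $(\ell,\kappa)$. Contraction with $[U]$ by means of $\ev$ is a $\sD(\Ran)$-linear factorization functor
\[
\Phi_U:\bKL_\kappa\to\bKL_\ell,
\]
which is convolution with $U$ at each point. We have $\Phi_{\cD_\kappa}\cong\mathrm{id}$. The dual functor $\Phi_U^\vee$ is defined by $U$ with its two affine factors exchanged.

The kernel of $\Phi_{U'}\Phi_U$ is the relative BRST reduction of $[U']\otimes[U]$. This is a factorization algebra with fibres in degree zero, so it equals $[U'*U]$. Thus
\begin{equation}\label{eq:compose}
\Phi_{U'}\circ\Phi_U\cong\Phi_{U'*U},\qquad\text{and likewise}\qquad\Phi_U[B]\cong[U*B].
\end{equation}

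The unit of $U$ makes $\Phi_U$ lax unital, so $\Phi_U(\eta_M)$ factors through a natural map
\begin{equation}\label{eq:lax}
\Phi_U(M)^+\to\Phi_U(M^+).
\end{equation}
On fibres, this map is given by $V^\ell\to U*V^\kappa$ at the inserted points. By \eqref{eq:FGZ}, it is an isomorphism when $U=A^n_\kappa$.

\begin{lemma}\label{lem:psi}
$\Psi_U\cong\Loc_\ell\circ\,\Phi_U\circ\Gamma_\kappa$.
\end{lemma}

\begin{proof}
The kernel of $\Phi_U$ in $\bKL_\ell\otimes\bKL_{-\kappa}$ is the direct image of $[U]$ under the diagonal of $\Ran$. Since $\Gamma_\kappa=\Loc_{-\kappa}^\vee$, the kernel of the composite is obtained by applying $\Loc_\ell\otimes\Loc_{-\kappa}$. This gives the localization of $[U]$ for the group $G\times G$.
\end{proof}

We call $M\in\bKL_\kappa$ \emph{split} if $\eta_M$ has a left inverse.

\begin{lemma}\label{lem:split}${}$
\begin{enumerate}
\item The objects $\Gamma\cF$ are split, and each $\Phi_U$ preserves split objects.
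\item Let $F$ be one of the functors $\Loc\circ\,\Phi_U$ or $\langle[U;\uN],-\rangle$. If $M$ is split, then $F(\eta_M)$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Loc(\eta_M)$ is invertible, so is $\Hom(M^+,\Gamma\cF)\to\Hom(M,\Gamma\cF)$. Taking $M=\Gamma\cF$ shows that this object is split. The second claim of (1) follows from \eqref{eq:lax}.

In (2), the arrow $\eta_M$ is a retract of the arrow $\eta_{M^+}$, so it suffices to treat the latter. The functor $F$ is the integral of a lax unital family of functors $F_\uz$. Hence $F(M^{++})$ is the integral over triples $\ux\subseteq\ux'\subseteq\uz$ of $F_\uz(M_\ux\otimes\text{vacuum})$, and the integrand is unital in $\uz$. By \eqref{eq:ran} and the contractibility of $\Ran_\ux$, forgetting $\ux'$ is an isomorphism $F(M^{++})\to F(M^+)$. The map $F(\eta_{M^+})$ is the section given by $\ux'=\uz$.
\end{proof}

\begin{defn}
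A vertex algebra $U$ of type $(\ell,\kappa)$ \emph{descends} if $\Loc_\kappa(M)=0$ implies $\Loc_\ell\Phi_U(M^+)=0$.
\end{defn}

\begin{prop}\label{prop:descent}
If $U'$ descends, then $\Psi_{U'}(\Loc M)\cong\Loc\Phi_{U'}(M^+)$. Moreover, $\Psi_{U'*U}\cong\Psi_{U'}\circ\Psi_U$ whenever the convolution is defined.
\end{prop}

\begin{proof}
Let $F(M)=\Loc\Phi_{U'}(M^+)$. By Lemmas \ref{lem:psi} and \ref{lem:split}, $F\circ\Gamma\cong\Psi_{U'}$, so the first claim follows from \eqref{eq:factor}. The object $M=\Phi_U\Gamma\cF$ is split, and therefore
\[
\Psi_{U'*U}\cF\cong\Loc\Phi_{U'}M\cong F(M)\cong\Psi_{U'}(\Loc M)\cong\Psi_{U'}\Psi_U\cF.\qedhere
\]
\end{proof}

\section{Proof of Main Theorem}\label{section:proof}

In this section $A=A^1_\kappa$, $\ell=\frac\kappa{\kappa+1}$ and $\Phi=\Phi_A$. By \eqref{eq:compose} and Theorem \ref{thm:kernel}, $\Phi$ is an equivalence with inverse $\Phi_{A^{-1}_\ell}$. We will show that it maps $\ker\Loc_\kappa$ onto $\ker\Loc_\ell$.

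\subsection{Three lemmas}

We write $\cN_\umu$ for the collection of modules $\cN_{\mu_i}$ at the points $y_i$.

\begin{lemma}\label{lem:coeff}
For every $M\in\bKL_\kappa$,
\[
\coeff_\umu(\Loc_\ell\Phi M)\simeq\big\langle[\cN;\cN_\umu],M^+\big\rangle.
\]
\end{lemma}

\begin{proof}
Since \eqref{eq:lax} is an isomorphism for $A$, Theorem \ref{thm:loc} (4) identifies the left side with $\int H_\umu\Phi(M^+)$. The kernel of the $\sD(\Ran)$-linear functor $H_\umu\circ\Phi$ is obtained by applying $H_\umu$ to $[A]$ in the factor $V^\ell$. The result is the Chevalley--Cousin complex of the BRST reduction of $A$, with the twisted BRST reductions of $A$ inserted at the points $y_i$. By Theorem \ref{thm:W} (1), each of these reductions has cohomology in a single degree. So the kernel is $[\cN;\cN_\umu]$, up to a shift and a line.
\end{proof}

The next lemma is a form of the Hochschild--Serre filtration.

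\begin{lemma}\label{lem:HS}
Let $U_0\subseteq U$ be chiral algebras with compatible integrable actions of $V^{-\kappa}$, such that $U_0$ and $U/U_0$ are flat over $X$. Let $N$ be an integrable $U$-module at $y_0$, and let $M'\in\bKL_\kappa$. Suppose that
\begin{equation}\label{eq:HS}
\big\langle[U_0;N,(U/U_0)_{y_1},\dots,(U/U_0)_{y_k}],M'\big\rangle=0
\end{equation}
for all $k\geq0$ and all distinct geometric points $y_1,\dots,y_k$ of $X\setminus y_0$. Then $\langle[U;N],M'\rangle=0$.
\end{lemma}

\begin{proof}
Let $Y_k$ be the space of $k$ distinct ordered points of $X\setminus y_0$. The terms of the complex $[U;N]$ are the $S_m$-coinvariants of the direct images of $U[1]^{\boxtimes m}\boxtimes N$ from $Y_m$. Let $F_k$ be the subcomplex spanned by the tensors with at most $k$ factors of $U$ that do not lie in $U_0$. This is an exhaustive increasing filtration in $\bKL_{-\kappa}$.

On $F_k/F_{k-1}$, the components of the differential that multiply two factors $U/U_0$, or that let such a factor act on $N$, are zero. What remains is the chiral product of $U_0$ and its action on $U/U_0$ and on $N$. Thus $F_k/F_{k-1}$ is obtained by taking de Rham cohomology over $Y_k$, and then $S_k$-coinvariants, of a family of objects of $\bKL_{-\kappa}$. Up to a shift, the fibres of this family are the objects appearing in \eqref{eq:HS}.

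Pairing the family with $M'$ gives a $D$-module on $Y_k$. Its geometric fibres vanish by base change and \eqref{eq:HS}, so it is zero. Hence $\langle F_k,M'\rangle=0$ for all $k$, and we conclude because the pairing preserves colimits.
\end{proof}

\begin{lemma}\label{lem:theta}
Let $P$ be a geometric point of $\Bun_G$, trivialized near a point $y_0$. There exists $\nu\in\Lambda^\vee$ such that $C(X,L^P;L_\nu)\neq0$, where $L_\nu$ is placed at $y_0$. If $\Lambda$ is unimodular, then $\Theta$ is a line bundle.
\end{lemma}

\begin{proof}
The bundle $P$ is Zariski locally trivial, so we may trivialize it away from finitely many points $x_j\neq y_0$. There $L^P\cong L$. The fibre $L^P_{x_j}$ is the twist of the vacuum module by an element of the loop group. It is a simple $L$-module, hence isomorphic to some $L_{\nu_j}$. By propagation of vacua,
\[
C(X,L^P;L_\nu)\cong C\big(X,L;L_\nu,(L_{\nu_j})_j\big).
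\]
If $\nu+\sum_j\nu_j\in\Lambda$, then by \cite[Section 4.9]{BD} the right side is concentrated in degree zero and is dual to a space of theta functions, of dimension $|\Lambda^\vee/\Lambda|^g$. This proves the first claim.

If $\Lambda$ is unimodular, it follows that every $C(X,L^P)$ is one-dimensional and lies in degree zero. The top cohomology sheaf of $\Theta$ is the usual sheaf of coinvariants. It is coherent because $L$ is $C_2$-cofinite, and it is locally free because it has a twisted connection. The map from $\Theta$ to this sheaf is an isomorphism on all geometric fibres, so $\Theta$ is a line bundle.
\end{proof}

\subsection{The coset argument}

\begin{prop}\label{prop:key}
If $M\in\bKL_\kappa$ and $\Loc_\ell(\Phi M)=0$, then $\Loc_\kappa(M)=0$.
\end{prop}

\begin{proof}
Fix a geometric point $P$ of $\Bun_G$, and extend scalars to its field of definition. Choose $y_0$ and $\nu$ as in Lemma \ref{lem:theta}. Let
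\[
U=(\cD_\kappa\otimes L)^P=\cD_\kappa^P\otimes L^P
\]
be the twist by $P$ with respect to the diagonal subalgebra $V^{\kappa+1}$, and let $N$ be the module $\cD_\kappa\otimes L_\nu$ at $y_0$. The commutant of $V^{\kappa+1}$ is not affected by the twist. So by Proposition \ref{prop:local} (2), $U$ contains the untwisted chiral algebra $U_0=\cN$.

By the same proposition, $N$ and all the fibres $(U/U_0)_y$ are direct sums of modules $\cN_\mu$. Hence, for $M'=M^+$, each pairing in \eqref{eq:HS} is a direct sum of pairings $\langle[\cN;\cN_\umu],M^+\rangle$. By Lemma \ref{lem:coeff} these are Whittaker coefficients of $\Loc_\ell(\Phi M)$, so they vanish. Lemma \ref{lem:HS} now gives
\[
\big\langle[U;N],M^+\big\rangle=0.
\]

On the other hand, $V^{-\kappa}$ acts on $U$ only through the factor $\cD_\kappa^P$. Therefore
\[
\ev\big([U;N],M^+\big)\cong\ev\big([\cD^P_\kappa],M^+\big)\otimes^![L^P;L_\nu].
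\]
Both factors on the right are unital sheaves. By \eqref{eq:ran} and Theorem \ref{thm:loc} (2),
\[
0=\big\langle[U;N],M^+\big\rangle\simeq\Loc_\kappa(M)_P\otimes C(X,L^P;L_\nu).
\]
The last factor is nonzero, so $\Loc_\kappa(M)_P=0$. Since $P$ was arbitrary, $\Loc_\kappa(M)=0$.
\end{proof}

\subsection{The duality argument}

\begin{prop}\label{prop:converse}
If $M\in\bKL_\kappa$ and $\Loc_\kappa(M)=0$, then $\Loc_\ell(\Phi M)=0$.
\end{prop}

\begin{proof}
By Theorem \ref{thm:kernel} (2), the dual equivalence $\Phi^\vee:\bKL_{-\ell}\to\bKL_{-\kappa}$ is convolution with $A^1_{-\ell}$. Proposition \ref{prop:key} at level $-\ell$ says that $\Loc_{-\ell}\circ(\Phi^\vee)^{-1}$ vanishes on $\ker\Loc_{-\kappa}$. By \eqref{eq:factor} there is a functor $E:\sD_{-\kappa}\to\sD_{-\ell}$ with
\[
\Loc_{-\ell}\cong E\circ\Loc_{-\kappa}\circ\,\Phi^\vee.
\]
Passing to dual functors and using Theorem \ref{thm:loc} (1), we obtain
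\[
\Gamma_\ell\cong\Phi\circ\Gamma_\kappa\circ E^\vee.
\]
Hence, for every $\cF\in\sD_\ell$,
\[
\Hom(\Loc_\ell\Phi M,\cF)\cong\Hom(\Phi M,\Phi\,\Gamma_\kappa E^\vee\cF)\cong\Hom(\Loc_\kappa M,E^\vee\cF)=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{prop:key} and \ref{prop:converse}, at every irrational level the equivalences defined by $A^1$ and $A^{-1}$ preserve the kernels of localization. By \eqref{eq:compose} and Theorem \ref{thm:kernel}, the same holds for every $A^n$. Since \eqref{eq:lax} is an isomorphism for $A^n$, we have
\[
\Loc\Phi_{A^n}(M^+)\cong\Loc\Phi_{A^n}(M).
\]
Thus $A^n$ descends, and Proposition \ref{prop:descent} gives
\begin{equation}\label{eq:intertwine}
\Psi_{A^n_\kappa}\circ\Loc_\kappa\cong\Loc_\ell\circ\,\Phi_{A^n_\kappa},\qquad\Psi_{A^m_\ell}\circ\Psi_{A^n_\kappa}\cong\Psi_{A^{m+n}_\kappa},
\end{equation}
where now $\frac1\ell=\frac1\kappa+n$. Also $\Psi_{A^0}\cong\Loc\circ\,\Gamma\cong\mathrm{id}$. It follows that $\Psi_{A^n_\kappa}$ and $\Psi_{A^{-n}_\ell}$ are mutually inverse. The last assertion of the theorem is the first isomorphism in \eqref{eq:intertwine}, evaluated on $[B]$.
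\end{proof}

\section{The Langlands functor and triality}\label{section:langlands}

\begin{proof}[Proof of Theorem \ref{thm:langlands}]
(1) Set $\kappa=\psi-1$ and $A=A^1_\kappa$. Then $\ell=1-\frac1\psi$, so $S$ maps $\sD_\psi$ to $\sD_{-1/\psi}$. It is an equivalence by Theorem \ref{thm:main} and Lemma \ref{lem:theta}.

The action of $\fn((t))$ on $L$ integrates to the loop group of the unipotent subgroup. That group acts transitively on $N_\cP$-bundles with full level structure at a point, so the pullback of $\Theta$ to $\Bun_{N_\cP}$ is constant. Hence tensoring with $\Theta$ does not change Whittaker coefficients.

Let $\cF'=\Theta^{-1}\otimes\cF$. We apply Lemma \ref{lem:coeff} to the split object $M=\Gamma\cF'$. By Lemmas \ref{lem:psi} and \ref{lem:split} and Theorem \ref{thm:loc} (1),
\[
\coeff_\umu(S\cF)\simeq\coeff_\umu(\Psi_A\cF')\simeq\big\langle[\cN;\cN_\umu],\Gamma\cF'\big\rangle\cong\big\langle\Loc[\cN;\cN_\umu],\cF'\big\rangle.
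\]
Since $\Lambda^\vee=\Lambda$, Proposition \ref{prop:local} (1) gives $[\cN;\cN_\umu]\simeq(V^{-\psi}_{\umu^*})^+\otimes[L]$. By Theorem \ref{thm:loc} (3), its localization is $\Loc(V^{-\psi}_{\umu^*})\otimes\Theta$. This proves the formula.

(2) The algebra $\cT_\kappa=\cD_\kappa\otimes L$ is of type $(\kappa+1,\kappa)$, and $\Phi_{\cT_\kappa}(M)=M\otimes[L]$. By Theorem \ref{thm:loc} (3) it descends. By Proposition \ref{prop:descent}, $\Psi_{\cT_\kappa}$ is the equivalence given by tensoring with $\Theta$. The same proposition shows, by induction on the number of factors, that the functor attached to a convolution product of algebras $A^n$ and $\cT$ is the composite of the functors attached to the factors. It is therefore an equivalence.

The algebra $A^{-1}*\cT*A^{-1}$ acts on levels by
\[
\psi\mapsto\frac\psi{1-\psi}\mapsto\frac1{1-\psi}\mapsto-\frac1\psi.
\]
This transformation and the transformations $\psi\mapsto\frac\psi{1\pm\psi}$ generate $\mathrm{PSL}_2(\mathbb Z)$ as a monoid.
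\end{proof}

\begin{remark}
By \eqref{eq:FGZ} and Theorem \ref{thm:W} (2), a convolution product with $r$ factors of the form $\cT$ decomposes as
\[
\bigoplus_{\lambda_0,\dots,\lambda_r\in\Lambda_+}V_{\lambda_0}\otimes T_{\lambda_0,\lambda_1}\otimes\cdots\otimes T_{\lambda_{r-1},\lambda_r}\otimes V_{\lambda_r^*}
\]
at suitable levels. Also, \eqref{eq:intertwine} shows that $\Psi_{A^n_\kappa}$ sends the localization of any collection of Weyl modules at level $\kappa$ to the localization of the Weyl modules with the same highest weights at level $\ell$. This was predicted in \cite[Section 1]{FG}.
\end{remark}

\begin{remark}
Theorem \ref{thm:main} gives a global meaning to triality. Let $G=\mathrm{GL}_m$, let $n>m$, and let $\cH$ be a rank one Heisenberg algebra. In the notation of \cite{CL}, the hook-type algebra $\cW^\psi(n-m,m)\otimes\cH$ has an integrable action of $V^{\psi-1}$. Its Feigin--Frenkel dual $\mathcal V^{1/\psi}(n,m)\otimes\cH$ has an integrable action of $V^{1-1/\psi}$. These two levels are related as in \eqref{eq:A}, with shift one. For generic $\psi$, the second algebra is the convolution of the first with the kernel; this is \cite[Theorem 10.2]{CL} together with \cite{CLNS}, up to the normalization of the Heisenberg factors. The twisted $D$-modules on $\Bun_{\mathrm{GL}_m}$ defined by the two algebras thus correspond under the equivalence $\Psi_{A^1_{\psi-1}}$, on every curve.
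\end{remark}

\end{document}
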